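\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\newcommand\CC{\mathbb C}
\newcommand\DD{\mathbb D}
\newcommand\TT{\mathbb T}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\XX{\mathcal X}
\newcommand\dd{\mathrm d}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\step[1]{\medskip\noindent\textbf{#1}\par\noindent}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Outliers of the planar jellium and the $\beta$-Bergman point process for $0<\beta<4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

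\begin{document}
\maketitle

\begin{abstract}
We consider the particles of a weakly confined two-dimensional Coulomb gas that stay at macroscopic distance from the background charge. At inverse temperature $\beta=2$ they are known to converge to the Bergman point process. We prove that they converge for every $0<\beta<4$ when the background has an analytic density on an analytic Jordan curve. Up to a conformal map, the limit depends only on $\beta$. It is conformally invariant, and its intensity is $4/\beta-1$ times that of the Bergman process. In particular, for backgrounds on the circle, the largest modulus has a universal heavy-tailed limit. The limit is identified by a uniqueness theorem for Gibbs states of a hyperbolic Coulomb gas, for which the range $0<\beta<4$ is optimal. The main tool is a weighted Bochner identity in which the interaction is shared equally between births and deaths.

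\medskip\noindent\textit{2020 MSC:} 60G55; 82B21; 60K35; 30H20.
\end{abstract}

\section{Introduction}

\subsection{The jellium at inverse temperature $\beta$}

Let $\nu$ be a compactly supported probability measure on $\CC$ with continuous potential $V(z)=\int\log|z-w|\,\dd\nu(w)$, and let $A$ be the area measure. The \emph{jellium} associated to $\nu$ at inverse temperature $\beta$ is the random vector $(x_1,\dots,x_n)$ whose law is proportional to
\begin{equation}\label{jellium}
\prod_{i<j}|x_i-x_j|^\beta\,\exp\Big(-\beta\big(n-1+\tfrac4\beta\big)\sum_iV(x_i)\Big)\prod_i\dd A(x_i).
\end{equation}
The total background charge $n-1+4/\beta$ makes the model equivariant under M\"obius maps. It equals $n+1$ when $\beta=2$.

Most particles settle near the support of $\nu$. Those which remain in a component of its complement are the \emph{outliers}. For $\beta=2$ and radial $\nu$, Butez and Garc\'ia-Zelada \cite{BG} proved that the outliers in a disk converge to the Bergman point process, the determinantal process of the Bergman kernel. They asked whether this process has an analogue at other temperatures. We give a positive answer for $0<\beta<4$, with the following backgrounds.

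\begin{assumption}\label{ass}
The measure $\nu$ is carried by a real-analytic Jordan curve $\Gamma$, and its density $\sigma$ with respect to arclength is positive and real-analytic.
\end{assumption}

\subsection{Results on the jellium}

We write $\DD_r$ for the disk of radius $r$ centered at $0$, $\DD=\DD_1$, $\TT=\partial\DD$ and
\[
L=\frac4\beta-1,\qquad \dd v(z)=\frac{\dd A(z)}{\pi(1-|z|^2)^2}.
\]
The Bergman point process of $\DD$ has intensity $v$.

\begin{theorem}[Outliers for the jellium]\label{main}
For every $0<\beta<4$ there is a point process $\mathcal B^\beta$ on $\DD$ with the following property. Let $\nu$ satisfy Assumption~\ref{ass}, let $U$ be either component of the complement of $\Gamma$ in the Riemann sphere, and let $\varphi:U\to\DD$ be a conformal bijection. Then
\[
\{\varphi(x_k):x_k\in U\}\xrightarrow[n\to\infty]{\mathrm{law}}\mathcal B^\beta .
\]
The law of $\mathcal B^\beta$ is invariant under the automorphisms of $\DD$, and its intensity is $Lv$.
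\end{theorem}

We call $\mathcal B^\beta$ the \emph{$\beta$-Bergman point process}. By \cite{BG}, $\mathcal B^2$ is the Bergman point process.

\begin{corollary}[Particle of extremal modulus]\label{extremal}
Let $0<\beta<4$ and let $\nu$ satisfy Assumption~\ref{ass} with $\Gamma=\TT$. Then $\max_k|x_k|$ converges in law to $x_\infty=1/\min\{|z|:z\in\mathcal B^\beta\}$, and
\[
\PP(x_\infty>t)=\Big(\frac4\beta-1\Big)t^{-2}+O(t^{-4})\qquad(t\to\infty).
\]
\end{corollary}

\subsection{Results on equilibrium states}

The bulk of the gas behaves as a conductor, so the outliers should interact through the Green function of $U$. In the disk this is $G=-\log s$, where
\[
s(x,y)=\Big|\frac{x-y}{1-x\bar y}\Big| .
\]
The total energy of a point is then a divergent sum. We therefore describe a configuration by the rate at which a new point would be inserted. Let $\XX$ be the set of functions
\[
\lambda(z)=(1-|z|^2)^{2-\beta/2}|f(z)|^\beta,\qquad f\not\equiv0\text{ holomorphic in }\DD,
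\]
with the topology of locally uniform convergence. We denote by $\omega=\omega(\lambda)$ the zeros of $f$, counted with multiplicity. Removing a zero $x$ turns $\lambda$ into $\lambda_x=\lambda/s(x,\cdot)^\beta\in\XX$. For $\psi\in C_c^\infty(\DD)$ we have the Poisson equation
\begin{equation}\label{poisson}
\sum_{x\in\omega}\psi(x)-L\int\psi\,\dd v=\frac1{2\pi\beta}\int\Delta\psi\,\log\lambda\,\dd A .
\end{equation}

\begin{definition}[Equilibrium state]
A random element $\lambda$ of $\XX$ is an \emph{equilibrium state} if, for all measurable $\Psi\ge0$,
\begin{equation}\label{gnz}
\EE\sum_{x\in\omega}\Psi(x,\lambda_x)=\EE\int\Psi(x,\lambda)\,\lambda(x)\,\dd v(x).
\end{equation}
It is \emph{complete} if $\sup_{x\in\DD}\EE\,\lambda(x)^{-q}<\infty$ for some $q>0$.
\end{definition}

Equation \eqref{gnz} is the Georgii--Nguyen--Zessin form of the Gibbs property \cite{NZ}. Completeness prevents the gas from thinning out near $\TT$.

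\begin{theorem}[Uniqueness of the equilibrium state]\label{unique}
For every $0<\beta<4$ there is exactly one complete equilibrium state, up to equality in law. Its zero set is $\mathcal B^\beta$.
\end{theorem}

\begin{remark}[The range is optimal]
There is no complete equilibrium state for $\beta\ge4$. For such a state, $u=\EE\log\lambda$ would be bounded by Lemma~\ref{basic}, which holds for all $\beta$. Since $L\le0$, \eqref{poisson} and \eqref{gnz} would give $\Delta u\ge c(1-|z|^2)^{-2}$, and the circular means of $u$ would tend to infinity.
\end{remark}

\subsection{Symmetries of the models}

Let $T$ be a M\"obius map with $T(\Gamma)\subset\CC$. We have $|Tx-Ty|^2=|T'(x)T'(y)||x-y|^2$, so the potential of $T_*\nu$ at $Tx$ is $V(x)+\frac12\log|T'(x)|$ plus a constant. Hence $T$ maps the jellium of $\nu$ to the jellium of $T_*\nu$, and it suffices to prove Theorem~\ref{main} for bounded $U$.

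If $T$ is an automorphism of $\DD$, it preserves $s$ and $v$, and $\lambda\mapsto\lambda\circ T$ preserves $\XX$. It therefore preserves the class of complete equilibrium states.

\section{Comments and perspectives}

\subsection{Related results}

At $\beta=2$, the theorem of \cite{BG} was extended to regular non-radial backgrounds by Butez, Garc\'ia-Zelada, Nishry and Wennman \cite{BGNW}, who list other temperatures among their open questions. See also \cite{SY} for equilibrium measures and \cite{PV} for the link with Gaussian analytic functions. These works rely on the determinantal structure. In physics, the analogous model of counterions near a charged line was studied by \v Samaj and Trizac \cite{ST}. For general $\beta$, confinement and density bounds were obtained by Ameur \cite{Am} and Thoma \cite{Th}. Their methods inspire Step~2 of Section~\ref{sec:jellium} and Lemma~\ref{density}, respectively. Gases confined exactly to a curve are treated in \cite{CJ}.

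Our Bochner identity is of the type introduced for jump processes by Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. Kondratiev, Kuna and Ohlerich \cite{KKO} observed that it applies at every activity when one minus the pair Boltzmann factor is positive definite. Here that kernel is $1-s^\beta$, which is positive definite only for $\beta\le2$. To cover $2<\beta<4$ we put half of the interaction in the birth rates and half in the death rates, so that the relevant kernel becomes $1-s^{\beta/2}$. This kernel remains positive definite when multiplied by a suitable weight vanishing on $\TT$. The weight plays the role of a Combes--Thomas conjugation and is what controls the influence of boundary conditions.

For the jellium we also use loop equations in the manner of Johansson \cite{Jo}, and Georgii's passage from canonical to grand canonical Gibbs measures \cite{Ge}.

\subsection{Open questions}

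We do not treat backgrounds with an area density. Theorem~\ref{unique} does not involve the background, so what remains is to show that their limit points come from complete equilibrium states. We also leave aside multiply connected regions and the scale of the extremal particle for $\beta\ge4$.

\section{Proof of a comparison inequality}

From now on $0<\beta<4$. The letters $c,C$ denote positive constants depending on $\beta$, and on $\nu$ in Section~\ref{sec:jellium}. Circles carry normalized arclength, and $P(x,\zeta)$ is the Poisson kernel of $\DD$. Put
\[
W(x)=\frac{1-|x|^2}{1+|x|^2},\qquad M=1-s^{\beta/2},\qquad K(x,y)=\frac{W(x)+W(y)}2\,M(x,y).
\]
For $x\in\omega$, let $\delta(x,\omega)$ be the distance, for the metric $s$, from $x$ to the other points of $\omega$. It equals $1$ if there are none.

\begin{lemma}[Positivity of the weighted kernel]\label{kernel}
For every finite $\omega\subset\DD$ and all real numbers $(b_x)_{x\in\omega}$,
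\[
\sum_{x,y}K(x,y)b_xb_y\ge c\Big\|\sum_xb_xW(x)P(x,\cdot)\Big\|^2_{L^2(\TT)}+c\sum_xW(x)\delta(x,\omega)^2b_x^2 .
\]
\end{lemma}

\begin{proof}
The kernel $t=1-s^2=(1-|x|^2)(1-|y|^2)/|1-x\bar y|^2$ is positive definite, and so are its powers. Since $\beta/4<1$,
\[
M=1-(1-t)^{\beta/4}=\sum_{m\ge1}\kappa_mt^m,\qquad \kappa_m\ge cm^{-2},\quad \kappa_{m+1}\ge c\kappa_m .
\]

\step{Step 1: The kernel without weight}
Let $\tilde\Delta=(1-|z|^2)^2\partial\bar\partial$, a non-positive self-adjoint operator on $L^2(v)$. For $m\ge2$ let $B_m$ be the Markov operator with kernel $(m-1)t^m$. We use the classical recursion for these Berezin transforms \cite[Chapter~2]{HKZ}. Differentiation gives $\tilde\Delta t^m=m(m-1)t^m-m^2t^{m+1}$, that is, $B_{m+1}=(1-\tilde\Delta/(m(m-1)))B_m$. Since $B_m$ tends strongly to the identity,
\[
B_m=\prod_{j\ge m}\Big(1-\frac{\tilde\Delta}{j(j-1)}\Big)^{-1}\ge e^{\tilde\Delta/(m-1)} .
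\]
Hence $M\ge c\sum_{m\ge1}m^{-3}e^{\tilde\Delta/m}\ge c(1-\tilde\Delta)^{-2}$ as quadratic forms. Mollify $\sum b_x\delta_x$ and apply the Cauchy--Schwarz inequality. For $\psi\in C_c^\infty(\DD)$ this gives
\[
\Big(\sum_xb_x\psi(x)\Big)^2\le C\|(1-\tilde\Delta)\psi\|_{L^2(v)}^2\sum_{x,y}M(x,y)b_xb_y .
\]
Take $\psi=\sum_xb_x\delta(x,\omega)^2\psi_x$, where $\psi_x$ is a rescaled bump with $\psi_x(x)=1$, supported in $\{s(x,\cdot)<\delta(x,\omega)/2\}$. The supports are disjoint and $\|(1-\tilde\Delta)\psi_x\|^2\le C\delta(x,\omega)^{-2}$. Therefore
\begin{equation}\label{unweighted}
\sum_{x,y}M(x,y)b_xb_y\ge c\sum_x\delta(x,\omega)^2b_x^2 .
\end{equation}

\step{Step 2: Adding the weight}
A direct computation gives
\[
\frac{t(x,y)}2\Big(\frac1{W(x)}+\frac1{W(y)}\Big)=\frac{1-|xy|^2}{|1-x\bar y|^2}=\int_\TT P(x,\zeta)P(y,\zeta)\,\dd\zeta .
\]
Thus $K(x,y)=\frac Mt(x,y)\int_\TT W(x)P(x,\zeta)\,W(y)P(y,\zeta)\,\dd\zeta$. The kernel $M/t-\kappa_1-cM$ is positive definite for small $c$. Apply this and \eqref{unweighted} to the numbers $b_xW(x)P(x,\zeta)$, integrate in $\zeta$, and use $\int P(x,\zeta)^2\dd\zeta=1/W(x)$.
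\end{proof}

Let $r<1$ and let $a$ be continuous and positive on $\overline\DD_r$. The \emph{gas with activity $a$} is the point process on $\DD_r$ with density proportional to
\[
\prod_{x\in\omega}a(x)\prod_{\{x,y\}\subset\omega}s(x,y)^\beta
\]
with respect to the Poisson process of intensity $v$.

\begin{proposition}[Comparison of two gases]\label{compare}
Let $h$ be continuous on $\overline\DD_r$. Denote by $\EE_\tau$ the expectation, and by $\rho_\tau v$ the intensity, of the gas with activity $ae^{\tau h}$. Put $Q=\int Wh\,(\rho_1-\rho_0)\,\dd v$. Then
\begin{equation}\label{cmp1}
\Big\|\int W(x)P(x,\cdot)(\rho_1-\rho_0)(x)\,\dd v(x)\Big\|_{L^2(\TT)}^2\le CQ .
\end{equation}
Let $F$ be bounded and measurable with $|F(\omega\cup\{x\})-F(\omega)|\le\gamma(x)$, where $\gamma$ is bounded and almost everywhere continuous. Then
\begin{equation}\label{cmp2}
|\EE_1F-\EE_0F|^2\le CQ\int_0^1\EE_\tau\sum_{x\in\omega}\frac{\gamma(x)^2}{W(x)\delta(x,\omega)^2}\,\dd\tau .
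\end{equation}
\end{proposition}

\begin{proof}
We first replace $v$ by a measure with finite support $I$, so that $\omega$ is a subset of $I$.

\step{Step 1: A Bochner identity}
Fix $\tau$ and let $\pi(\omega)>0$ be the square root of the probability of $\omega$. Let $\omega^x$ be $\omega$ with the occupation of $x$ reversed, and $\nabla_xu(\omega)=u(\omega^x)-u(\omega)$. Define
\[
b_x(\omega)=\pi(\omega^x)\nabla_xu(\omega),\qquad \mathcal Lu=\frac1\pi\sum_{x\in I}b_x,\qquad \mathcal L_Wu=\frac1\pi\sum_{x\in I}W(x)b_x .
\]
Both operators generate irreducible reversible chains, and
\begin{equation}\label{dirichlet}
-\EE[F\mathcal L_Wu]=\sum_\omega\pi(\omega)\sum_{x\in\omega}W(x)\nabla_xF(\omega)\,b_x(\omega).
\end{equation}
The same holds for $\mathcal L$ with $W$ replaced by $1$. We claim that
\begin{equation}\label{bochner}
\EE[\mathcal Lu\,\mathcal L_Wu]\ge\sum_\omega\Big(\sum_{x,y\in\omega}+\sum_{x,y\in I\setminus\omega}\Big)K(x,y)b_x(\omega)b_y(\omega).
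\end{equation}

The left side is $\sum_\omega\sum_{x,y\in I}\frac12(W(x)+W(y))b_xb_y$. Its diagonal terms agree with those on the right, because $M(x,x)=1$. For $x\ne y$, group the four configurations which agree outside $\{x,y\}$. Let $\Pi$ be the product of the values of $\pi$ at the two of them containing exactly one of $x,y$. The factor $\pi(\omega^x)\pi(\omega^y)$ equals $\Pi$ when $\omega$ contains both or neither of $x,y$. Otherwise it equals $s(x,y)^{\beta/2}\Pi=(1-M(x,y))\Pi$. So, after subtracting the right side of \eqref{bochner}, all four terms $\nabla_xu\nabla_yu$ carry the same non-negative coefficient. Their sum is $(\nabla_x\nabla_yu)^2$, which proves the claim.

\step{Step 2: Linear response}
Let $N_h=\sum_{x\in\omega}h(x)$ and solve $-\mathcal Lu=N_h-\EE N_h$. Since $W(x)\nabla_xN_h=\nabla_xN_{Wh}$, \eqref{dirichlet} shows that the left side of \eqref{bochner} equals $Q_\tau:=\Cov(N_{Wh},N_h)$. It also gives, for all $F$,
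\begin{equation}\label{response}
\frac{\dd}{\dd\tau}\EE_\tau F=\Cov(F,N_h)=\sum_\omega\pi(\omega)\sum_{x\in\omega}\nabla_xF(\omega)\,b_x(\omega).
\end{equation}
In particular $\int_0^1Q_\tau\dd\tau=Q$. By Lemma~\ref{kernel}, the sum over $I\setminus\omega$ in \eqref{bochner} is non-negative, and
\[
\sum_\omega\Big\|\sum_{x\in\omega}b_xW(x)P(x,\cdot)\Big\|^2+\sum_\omega\sum_{x\in\omega}W(x)\delta(x,\omega)^2b_x^2\le CQ_\tau .
\]
Apply \eqref{response} to $F=\sum_{x\in\omega}W(x)P(x,\zeta)$, and use the first sum and the Cauchy--Schwarz inequality in $(\omega,\tau)$. This gives \eqref{cmp1}. The second sum gives \eqref{cmp2} in the same way.

\step{Step 3: The continuum limit}
Let $I$ be the set of centers of the cells of a fine square grid inside $\DD_r$, each carrying the $v$-mass of its cell. Move each point of the discrete gas independently to a uniform position in its cell. As the mesh tends to zero, the $k$-point densities of the resulting law converge almost everywhere and are bounded by $C_{a,h,r}^k$. Hence this law converges in total variation to that of the continuous gas.

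Apply the discrete inequalities to the average of $F$ over these displacements. Both sides converge by dominated convergence. The only singular factor is $\delta^{-2}$. Together with the interaction, it is dominated by a sum of integrable terms $C(1+s(x,y)^{\beta-2})$.
\end{proof}

\section{Proof of the main results}

\subsection{Results for equilibrium states}

For $\lambda\in\XX$ put $\lambda^{[r]}=\lambda/\prod_{x\in\omega\cap\DD_r}s(x,\cdot)^\beta$, $\ell=\log\lambda$ and $\ell^{[r]}=\log\lambda^{[r]}$. Correlation functions $\rho^{(k)}$ are taken with respect to $v$.

\begin{lemma}[First properties]\label{basic}
Let $\lambda$ be an equilibrium state.
\begin{enumerate}
\item Given $\lambda^{[r]}$, the process $\omega\cap\DD_r$ is the gas with activity $\lambda^{[r]}$.
\item We have $\rho^{(k)}\le C^k$ and $\EE\lambda(x)^2\le C$.
\item For all $q,D>0$, the set $\mathcal S(q,D)$ of laws of equilibrium states with $\sup_x\EE\lambda(x)^{-q}\le D$ is compact. The moments of $\ell(x)$ are bounded uniformly in $x$ on this set.
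\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{gnz} there is almost surely no zero on $\partial\DD_r$. Removing a zero in $\DD_r$ does not change $\lambda^{[r]}$, so \eqref{gnz} holds for $x\in\DD_r$ under the conditional law. Iterating it gives the first point. The second follows from Corollary~\ref{gasbounds} by letting $r\to1$.

The sub-mean value property and Montel's theorem give tightness. Equation \eqref{gnz} passes to the limit by Hurwitz's theorem and the second point, and the bound on $\lambda^{-q}$ passes by Fatou's lemma. The moments of $\ell(x)$ are controlled by those of $\lambda(x)^2$ and $\lambda(x)^{-q}$.
\end{proof}

For $|x|=r$ we have
\begin{equation}\label{inner}
\ell^{[r]}(x)=\ell(x)+\beta\sum_{y\in\omega\cap\DD_r}G(x,y).
\end{equation}
The disk $\DD_r$ lies in a horodisk whose boundary passes through $x$. All positive integer powers of $G(x,\cdot)$ are $v$-integrable on such a horodisk, with integrals independent of $x$. By Lemma~\ref{basic}, the sum in \eqref{inner} therefore has bounded moments. Moreover, its part outside $B(x,R)=\{s(x,\cdot)<R\}$ tends to zero in $L^2$ as $R\to1$, uniformly in $r$.

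\begin{lemma}[Influence of the boundary values]\label{influence}
Let $(\lambda_0,\lambda_1)$ be any coupling of two equilibrium states, with zeros $\omega_0,\omega_1$, and put
\[
\eta_r^2=\EE\big\|\ell_1^{[r]}-\ell_0^{[r]}\big\|^2_{L^2(\partial\DD_r)} .
\]
Let $F$ and $\gamma$ be as in Proposition~\ref{compare}, with $\gamma$ supported in $\{1-|x|\ge10(1-r)\}$. Then
\[
|\EE F(\omega_1)-\EE F(\omega_0)|^2\le C(\eta_r+\eta_r^2)\int\frac{\gamma^2}W\,\dd v .
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{compare} with $a=\lambda_0^{[r]}$ and $h=\ell_1^{[r]}-\ell_0^{[r]}$, which is harmonic in $\DD_r$. Corollary~\ref{gasbounds} applies to all the interpolating gases. Since $\delta(x,\omega)^{-2}\le4+\sum_{0<s(x,y)<1/2}s(x,y)^{-2}$, it bounds the integral in \eqref{cmp2} by $C\int\gamma^2W^{-1}\dd v$. It remains to prove $\EE Q\le C(\eta_r+\eta_r^2)$.

Write $\|h\|$ for the norm in $L^2(\partial\DD_r)$ and $\tilde h(x)=h(rx)$. The function $\tilde h$ is the Poisson integral of its values on $\TT$. So \eqref{cmp1} gives $Q\le C\|h\|\sqrt Q+E$, where
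\[
E=\int_{\DD_r}W|h-\tilde h|(\rho_0+\rho_1)\,\dd v .
\]
Hence $Q\le C\|h\|^2+2E$. By Fourier expansion, the $L^2$ norm of $h-\tilde h$ on the circle of radius $\varrho<r$ is at most
\[
\|h\|\sup_{k\ge1}(\varrho/r)^k(1-r^k)\le C\|h\|\frac{1-r}{1-\varrho}.
\]
Also $\rho_i(x)=\EE[\lambda_i(x)\mid\lambda_i^{[r]}]$ has bounded second moment. Therefore
\[
\EE E\le C\eta_r\int_0^r\frac{1-r}{(1-\varrho)^2}\,\dd\varrho\le C\eta_r .\qedhere
\]
\end{proof}

\begin{lemma}[The zeros determine the state]\label{determine}
If two complete equilibrium states are coupled so that $\omega_0=\omega_1$, then $\lambda_0=\lambda_1$ almost surely.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be smooth, supported in $[1,2]$, with integral $1$. Put
\[
g_k(x)=\frac{1-|x|^2}k\,\chi\Big(\frac1k\log\frac1{1-|x|^2}\Big).
\]
Then $g_kv$ is a probability measure, of the form $\dd m_k(\varrho)\,\dd\zeta$ in polar coordinates. For every smooth function $\psi$ of the angle, $\int|\Delta(\psi g_k)|\dd A=O(1/k)$. For a complete state, \eqref{poisson} thus gives $\sum_{x\in\omega}\psi g_k(x)\to L\int_\TT\psi$ in $L^1$.

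Let $F$ be bounded and continuous on $\XX$. Since $\lambda_x\to\lambda$ as $|x|\to1$, and $\sum_{x\in\omega}g_k(x)$ is bounded in $L^2$, \eqref{gnz} yields
\[
\EE\Big[F(\lambda)\int\psi g_k\lambda\,\dd v\Big]=\EE\sum_{x\in\omega}\psi g_k(x)F(\lambda_x)\longrightarrow L\,\EE F\int_\TT\psi .
\]
The functions $\bar\lambda^k(\zeta)=\int\lambda(\varrho\zeta)\,\dd m_k(\varrho)$ are bounded in $L^2(\PP\otimes\dd\zeta)$, so they converge weakly to $L$. This holds for both states, and it remains true on the probability space of the coupling.

Now $h=\ell_1-\ell_0$ is harmonic with bounded second moments. Hence $h(\varrho\,\cdot)$ converges in $L^2(\PP\otimes\dd\zeta)$ to some $h^*$ as $\varrho\to1$. On the set $E=\{0<h^*<D\}$,
\[
|\lambda_1-e^{h^*}\lambda_0|\le(\lambda_1+e^D\lambda_0)\min(1,|h-h^*|),
\]
so $\bar\lambda_1^k-e^{h^*}\bar\lambda_0^k\to0$ in $L^1(E)$. Taking weak limits gives $L\int_E(1-e^{h^*})=0$, and $E$ is null. By symmetry $h^*=0$, and so $h=0$.
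\end{proof}

\begin{proof}[Proof of uniqueness in Theorem~\ref{unique}]
Consider two complete equilibrium states. They belong to a common set $\mathcal S(q,D)$, and constants in this proof may depend on $q$ and $D$.

\step{Step 1: Coupling the points in an annulus}
By \eqref{inner}, the independent coupling has $\eta_r\le C$ for all $r$. Fix $J\ge1$ and consider the annuli
\[
A_j=\{e^{-(j+1)J}<1-|x|\le e^{-jJ}\},\qquad m<j\le2m .
\]
They satisfy $\int_{A_j}W\dd v\le CJ$. Let $T_j$ be the infimum, over all couplings, of
\[
\EE\sum_{x\in(\omega_0\triangle\omega_1)\cap A_j}W(x).
\]
The cost is a lower semicontinuous metric, so the Kantorovich--Rubinstein theorem \cite[Theorem~1.14]{Vi} applies. It says that $T_j$ is the supremum of $\EE F_j(\omega_1)-\EE F_j(\omega_0)$ over bounded measurable $F_j$ whose increments are bounded by $W1_{A_j}$.

Apply Lemma~\ref{influence} to $F=\sum_jF_j$, with $r$ close enough to $1$. We get $\sum_jT_j\le C\sqrt{mJ}$. Hence $T_j\le C\sqrt{J/m}$ for some $j$. We extend a nearly optimal coupling in this annulus to a coupling of $\lambda_0$ and $\lambda_1$.

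\step{Step 2: Coupling the boundary values}
For every $\varepsilon>0$ there are $R<1$ and $\varepsilon'>0$ such that, for every coupling and every $x\in\DD$,
\begin{equation}\label{stability}
\PP\big(\omega_0\ne\omega_1\text{ on }B(x,R)\big)\le\varepsilon'\quad\Longrightarrow\quad\EE(\ell_1(x)-\ell_0(x))^2\le\varepsilon .
\end{equation}
Otherwise, move the offending points to $0$ by automorphisms and extract a limit of the couplings, using Lemma~\ref{basic}. This limit would contradict Lemma~\ref{determine}. By the remarks following \eqref{inner}, after enlarging $R$ and decreasing $\varepsilon'$, \eqref{stability} also holds for $\ell_i^{[r]}(x)$ with $r=|x|$.

Take $J$ large in terms of $R$, use the coupling of Step~1, and set $1-r=e^{-(j+1/2)J}$. The balls $B(r\zeta,R)$ lie in $A_j$. A point $y$ belongs to $B(r\zeta,R)$ for a set of $\zeta\in\TT$ of measure at most $C_RW(y)$. The premise of \eqref{stability} therefore holds at $x=r\zeta$ outside a set of $\zeta$ of measure $C_R\sqrt{J/m}/\varepsilon'$. For $m$ large, we obtain $\eta_r^2\le2\varepsilon$ with $r$ as close to $1$ as we wish.

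\step{Step 3: Conclusion}
Let $F$ be bounded and depend only on the points in a fixed closed disk of $\DD$. Lemma~\ref{influence} and Step~2 give $\EE F(\omega_1)=\EE F(\omega_0)$. The two zero sets thus have the same law. Couple them to be equal and apply Lemma~\ref{determine}.
\end{proof}

\subsection{Results for the jellium}\label{sec:jellium}

We now show that every limit point of the outliers is the zero set of a complete equilibrium state. This also proves the existence of such a state.

\begin{proof}[Proof of Theorem~\ref{main} and of existence in Theorem~\ref{unique}]
We may assume that $U$ is bounded. Let $d(x)=\min(1,\operatorname{dist}(x,\Gamma))$, let $[x,y]$ be the chordal distance, and let $o=\varphi^{-1}(0)$. Recall that $\varphi$ extends conformally across $\Gamma$, and that $V$ is Lipschitz and smooth up to $\Gamma$ from each side.

\step{Step 1: Splitting the interaction}
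Put
\[
g(x,y)=\log|x-y|-V(x)-V(y)+\int V\dd\nu,\qquad \dd m=e^{-4V}\dd A .
\]
Then $\int g(x,y)\dd\nu(y)=0$, and the law \eqref{jellium} is $\PP_n=Z_n^{-1}\exp(\beta\sum_{i<j}g(x_i,x_j))\,m^{\otimes n}$.

Let $G_\Gamma$ be the Green function of the complement of $\Gamma$ in the sphere, equal to zero between different components. Let $\varpi_x$ be the harmonic measure from $x$. Then
\[
g=-G_\Gamma-H,\qquad H(x,y)=-\iint g\,\dd\varpi_x\dd\varpi_y .
\]
The kernel $H$ is harmonic in each variable off $\Gamma$. It is positive definite, being the mutual Coulomb energy of $\varpi_x-\nu$ and $\varpi_y-\nu$. Expressing $G_\Gamma$ through conformal maps gives
\begin{equation}\label{Hsize}
H(x,y)=-\log\big([x,y]+d(x)+d(y)\big)+O(1).
\end{equation}

For a configuration $\omega=\{x_i\}$ define
\[
X=\sum_ig(\cdot,x_i),\qquad S=\sum_iG_\Gamma(\cdot,x_i),\qquad\Phi=-\sum_iH(\cdot,x_i)=X+S .
\]
Thus $\Phi$ is the harmonic extension of $X|_\Gamma$. A subscript $i$ will mean that $x_i$ is omitted. We have $\Delta X=2\pi\vartheta$ with $\vartheta=\sum_i\delta_{x_i}-n\nu$, and $\int X\dd\nu=0$. With $\mathsf z_n=nZ_{n-1}/Z_n$,
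\begin{equation}\label{insertion}
\EE_n\sum_i\Psi(x_i,\omega\setminus x_i)=\mathsf z_n\int\EE_{n-1}\big[\Psi(x,\omega)e^{\beta X(x)}\big]\dd m(x).
\end{equation}

We shall also use the probability measures
\[
\PP^{\tau,j}\propto e^{\tau\beta\Phi(z)-j\beta S(o)}\,\PP_n,\qquad z\in U,\quad d(z)\ge1/n,\quad|\tau|\le2,\quad j\in\{0,1\}.
\]
They give each particle the extra weight $e^\phi$, where $\phi=-\tau\beta H(z,\cdot)-j\beta G_\Gamma(o,\cdot)$.

\step{Step 2: A logarithmic bound on the potential}
We claim that under each $\PP^{\tau,j}$ there is a random variable $Y\ge\log n$, with $\EE Y^k\le C_k(\log n)^k$, such that
\begin{equation}\label{potential}
|X(w)|\le Y+\max_i\log_+\frac1{[w,x_i]}\qquad\text{for all }w .
\end{equation}

The function $X_i$ is subharmonic off $\Gamma$, so its maximum $M_i$ is attained on $\Gamma$. Cauchy's estimate at scale $1/n$ shows that $e^{X_i}$ is $Cne^{M_i}$-Lipschitz on the sphere. The weight $e^\phi$ is at most $n^C$ everywhere and at least $n^{-C}$ near $\Gamma$. Hence the conditional density of $x_i$ with respect to $m$ is at most $n^Ce^{\beta(X_i-M_i)}$. It follows that
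\[
Y_0=\log n+\max_i\big(M_i-X_i(x_i)\big)
\]
has the required moments.

On the chordal disk of radius $e^{-CY_0}$ around $x_i$, the Lipschitz bound gives $X_i\ge X_i(x_i)-1$. As $\max X\le M_i+C$, we get $X\ge\max X-CY_0+\log[\cdot,x_i]$ on this disk. Outside these disks $X$ is superharmonic, so $X\ge\max X-CY_0$ there. Integrating against $\nu$ gives $0\le\max X\le CY_0$, and \eqref{potential} follows.

By \eqref{potential}, averages of $|X|$ over disks or arcs of size at least $c/n$ are at most $CY$. Also $|\Phi|\le CY$ on $\{d\ge1/n\}$. Testing $\Delta X$ against a bump shows that a disk $B$ of radius at least $c/n$ with $2B\cap\Gamma=\emptyset$ contains at most $CY$ particles. In particular, for $y\ge1/n$, at most $CY/y$ particles have $d\ge y$.

\step{Step 3: The gas acts as a conductor}
There is a bounded harmonic function $\mathfrak m$ on $U$ such that, uniformly in the parameters above,
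\begin{equation}\label{gauss}
\EE^{\tau,j}\Phi(z)=\tau H(z,z)+\mathfrak m(z)+O\Big(\frac{\log^2n}{n\,d(z)}\Big).
\end{equation}
Moreover, fix $z,w_1,\dots,w_k\in U$ and let $F$ be a smooth function of $S(w_1),\dots,S(w_k)$, bounded with bounded gradient. Then, uniformly in $\tau$ and $j$,
\begin{equation}\label{indep}
\Cov^{\tau,j}(\Phi(z),F)\longrightarrow0 .
\end{equation}

To prove this, choose a vector field $\xi$ tangent to $\Gamma$ such that
\begin{equation}\label{transport}
\int\xi\cdot\nabla\psi\,\dd\nu=\int\psi\,\dd(\varpi_z-\nu)\qquad\text{for all smooth }\psi .
\end{equation}
Its tangential component is $1/\sigma$ times a primitive of $\nu-\varpi_z$. In the coordinate $u=\varphi(x)$, the only part of this primitive that depends on $z$ is a constant multiple of
\[
\log\big(1-\overline{\varphi(z)}u\big)-\log\big(1-\varphi(z)/u\big).
\]
So $\xi$ has a bounded holomorphic extension to $\{d(x)<4c_0\min(1,|x-z|)\}$ for small $c_0$. We cut it off smoothly between the levels $c_0$ and $2c_0$, with $c_0$ so small that it vanishes near $o$ and the $w_a$. Then $|\nabla^l\xi|\le C|x-z|^{-l}$ for $l\le3$. For each dyadic $\varrho\ge c\,d(z)$, the part of the support of $\bar\partial\xi$ where $|x-z|\asymp\varrho$ is covered by $O(1)$ disks $B$ of radius comparable to $\varrho$ with $4B\cap\Gamma=\emptyset$.

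Let $k(x,y)=\operatorname{Re}\frac{\xi(x)-\xi(y)}{x-y}$. By \eqref{transport},
\[
\int k(x,y)\,\dd\nu(y)=\xi\cdot\nabla V(x)-H(z,x)+e,\qquad\iint k\,\dd\nu\dd\nu=2e,
\]
where $e=\int V\dd(\varpi_z-\nu)$. Integrate by parts along $\xi$ in every variable and expand $\sum\delta_{x_i}=n\nu+\vartheta$. We obtain the loop equation
\begin{equation}\label{loop}
\EE^{\tau,j}\Big[F\Big(\beta n\Phi(z)+\frac\beta2\mathcal R+\sum_i\psi(x_i)\Big)+\sum_i\xi(x_i)\cdot\nabla_iF\Big]=0,
\end{equation}
where
\[
\mathcal R=\iint_{x\ne y}k\,\dd\vartheta\dd\vartheta+\sum_i\operatorname{Re}\partial\xi(x_i),\qquad
\psi=\Big(1-\frac\beta4\Big)(\operatorname{div}\xi-4\xi\cdot\nabla V)+\xi\cdot\nabla\phi .
\]

Since $\xi$ is tangent to $\Gamma$, the function $\psi$ is continuous. On each side of $\Gamma$ it satisfies $|\nabla^l\psi|\le C|x-z|^{-1-l}$ for $l\le2$. Step~2 then gives
\[
\Big|\int\psi\,\dd\vartheta\Big|=\frac1{2\pi}\Big|\int X\Delta\psi\Big|\le\frac{CY}{d(z)} .
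\]
The same bound applies to $\xi\cdot\nabla G_\Gamma(w_a,\cdot)$, which vanishes on $\Gamma$. It therefore controls the last term in \eqref{loop}. On $\Gamma$, $\operatorname{div}\xi$ is twice the arclength derivative of the tangential component of $\xi$. So \eqref{transport} gives $\int\psi\,\dd\nu=-\beta(\tau H(z,z)+\mathfrak m(z))$, with
\[
\mathfrak m(z)=\frac L4\int(2\log\sigma+4V)\,\dd(\varpi_z-\nu).
\]

It remains to bound $\mathcal R$. By a partition of unity, write $\xi=\sum_B\xi_B$, where $\xi_B$ is the Cauchy transform of a piece of $\bar\partial\xi$ supported in a disk $B$ of radius $\varrho$. Then $|\nabla\xi_B|\le C/\varrho$ and
\[
\frac{\xi_B(x)-\xi_B(y)}{x-y}=-\frac1\pi\int_B\frac{\bar\partial\xi_B(w)}{(x-w)(y-w)}\,\dd A(w).
\]
Split $\vartheta$ into the particles in $2B$, of which there are at most $CY$, and the rest $\vartheta'$. By Step~2 and the gradient estimate for harmonic functions, $|\int(x-w)^{-1}\dd\vartheta'(x)|\le CY/\varrho$ for $w\in B$. For the particles outside $2B$, the terms $\partial\xi_B(x_i)$ restore the missing diagonal. Each of the near--near, near--far and far--far contributions is thus at most $CY^2/\varrho$. Summing over $B$ gives $|\mathcal R|\le CY^2/d(z)$.

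Dividing \eqref{loop} by $\beta n$ proves \eqref{gauss} and \eqref{indep}. Integrating \eqref{gauss} in $\tau$ gives
\begin{equation}\label{laplace}
\log\EE^{0,j}e^{\tau\beta\Phi(z)}=\frac{\beta\tau^2}2H(z,z)+\beta\tau\,\mathfrak m(z)+O\Big(\frac{\log^2n}{n\,d(z)}\Big).
\end{equation}

\step{Step 4: The fugacity diverges}
Fix a small $\varepsilon>0$ and let $y_0=n^{\varepsilon-1}$. We show that
\begin{equation}\label{fugacity}
\mathsf z_n\ge c\,n^{2-\beta/2-3\varepsilon}.
\end{equation}

Use the sub-mean value property at scale $1/n$. Near $\Gamma$, the Euclidean intensity of $\PP_n$ at $x$ is at most $Cn^2$ times the expected number of particles within $1/n$ of $x$. Its integral along $\Gamma$, or along a parallel curve at distance at most $1/n$, is therefore at most $Cn^2$. This has two consequences:
\begin{equation}\label{layer}
\EE_n\sum_iH(x_i,x_i)\le n\log n+Cn,\qquad
\mathsf z_n\int_{U\cap\{d\le y_0\}}\EE_{n-1}e^{\beta\Phi}\,\dd m\le Cn^2y_0 .
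\end{equation}
The first uses \eqref{Hsize}. The second uses that $e^{\beta\Phi}$ is subharmonic in $U$ and equals $e^{\beta X}$ on $\Gamma$.

Let $\chi$ be a cutoff, smooth at scale $y_0$, equal to $1$ on $\{d\le y_0\}$ and to $0$ on $\{d\ge2y_0\}$. For $x$ in its support, let $x'\in U$ be the point at distance $y_0$ from $\Gamma$ on the normal through $x$. By \eqref{insertion} and \eqref{laplace},
\begin{equation}\label{removal}
\EE_n\sum_i\chi(x_i)e^{\beta(\Phi_i(x_i')-X_i(x_i))}=\mathsf z_n\int\chi(x)\,\EE_{n-1}e^{\beta\Phi(x')}\dd m(x)\le C\mathsf z_ny_0^{1-\beta/2}.
\end{equation}

We bound the left side from below by Jensen's inequality. By Step~2, its total weight is $\bar n=\EE_n\sum\chi(x_i)=n-O(y_0^{-1}\log n)$. By \eqref{Hsize},
\[
\Phi_i(x_i')=\Phi(x_i')+\log(1/y_0)+O(1).
\]
The function $x\mapsto\chi(x)\Phi(x')$ has second derivatives $O(Y/y_0^2)$, so its integral against $\vartheta$ is $O(Y^2/y_0)$. Its integral against $n\nu$ has mean $O(n)$ by \eqref{gauss}.

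On the other hand, $X_i\le\Phi_i$, and positive definiteness of $H$ gives $\sum_i\Phi_i(x_i)\le\sum_iH(x_i,x_i)$. The terms with $\chi(x_i)\ne1$ contribute $O(Y^2/y_0)$ to the left side of this inequality. With \eqref{layer}, we find
\[
\frac1{\bar n}\,\EE_n\sum_i\chi(x_i)\big(\Phi_i(x_i')-X_i(x_i)\big)\ge-\log(ny_0)-C .
\]
So the left side of \eqref{removal} is at least $cn(ny_0)^{-\beta}$, which proves \eqref{fugacity}.

\step{Step 5: Lower bounds and tightness}
Identify $U$ with $\DD$ through $\varphi$, so that $o=0$. For $x\in U$ put
\[
\Theta(x)=e^{\beta\Phi(x)-\frac\beta2H(x,x)-\beta\mathfrak m(x)},\qquad
\Lambda(x)=\frac{e^{\beta X(x)}}{\Theta(x)}\frac{\dd m}{\dd v}(x),\qquad\lambda=\frac\Lambda{\Lambda(0)} .
\]
Up to a bounded harmonic function, $H(x,x)$ equals $-\log(1-|x|^2)$. Hence
\[
\Lambda(x)=(1-|x|^2)^{2-\beta/2}e^{\mathfrak h(x)}\prod_{x_i\in U}s(x,x_i)^\beta ,
\]
where $\mathfrak h$ is deterministic, bounded and harmonic. Thus $\lambda\in\XX$, and its zeros are the outliers.

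Let $\PP^\sharp\propto\Lambda(0)\PP_{n-1}$ and $\alpha_n=\mathsf z_n\EE_{n-1}\Lambda(0)$. Write $\lambda^x=|x|^\beta\lambda_x$ for the normalized version of $\lambda_x$. Then \eqref{insertion} becomes
\begin{equation}\label{linked}
\EE_n\sum_{x\in\omega(\lambda)}\Psi(x,\lambda^x)=\alpha_n\int\EE^\sharp\big[\Psi(x,\lambda)\lambda(x)\Theta(x)\big]\dd v(x).
\end{equation}
By Lemma~\ref{density}, the outliers have bounded one- and two-point functions with respect to $v$. In particular $\alpha_n\EE^\sharp[\lambda(x)\Theta(x)]\le C$. By \eqref{laplace}, $\EE^\sharp\Theta(x)=1+o(1)$ uniformly on $\{d\ge y_0\}$. Taking $x=0$ shows $\alpha_n\le C$.

Let $p,q,w$ be as in Lemma~\ref{fractions}. Let $T_z$ be an automorphism with $T_z(0)=z$, and put $w_z=w\circ T_z^{-1}$. Apply that lemma to $\Lambda\circ T_z$, let $r\to1$, and multiply by $\Lambda(0)^q$. Since $\Lambda(0)\le\Lambda_x(0)$, we obtain
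\begin{equation}\label{lower}
\lambda(z)^{-q}\le C_z\mathcal E_n+C\sum_{x\in\omega(\lambda),\ d(x)>y_0}w_z(x)\,\lambda^x(x)^{-q},
\end{equation}
where $C_z$ is locally bounded and
\[
\mathcal E_n=\Lambda(0)^q\Big(1+\sum_{x_i\in U,\ d(x_i)\le y_0}d(x_i)^pe^{pS_i(x_i)}\Big).
\]
By \eqref{linked} and H\"older's inequality, the mean of the sum in \eqref{lower} is at most
\[
\int_{d>y_0}w_z\,(\alpha_n\EE^\sharp[\lambda\Theta])^{1-q}(\alpha_n\EE^\sharp\Theta)^q\,\dd v\le C\alpha_n^q ,
\]
uniformly in $z$.

We check that $\mathcal E_n\to0$ in probability. The intensity bound for $\PP_{n+1}$ gives $\mathsf z_{n+1}\EE_n[\Lambda(0)\Theta(0)]\le C$, while $\EE_n\Theta(0)^{-1}\le C$ by \eqref{laplace}. So $\mathsf z_{n+1}\Lambda(0)$ is tight. By \eqref{insertion} and \eqref{layer}, the sum of $e^{\beta S_i(x_i)}$ over the particles appearing in $\mathcal E_n$ has mean at most $Cn^2y_0$. By H\"older's inequality, the sum in $\mathcal E_n$ has mean at most $Cy_0^pn^{1-q}(n^2y_0)^q$. With \eqref{fugacity}, $\mathcal E_n$ is of order at most
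\[
n^{1-p(1+L/2)+C\varepsilon}
\]
in probability. As $p(1+L/2)>1$, this tends to zero for small $\varepsilon$.

Taking $z=0$ in \eqref{lower} now gives $\alpha_n\ge c$. Hence
\[
\EE^\sharp\lambda(x)^{1/2}\le\big(\EE^\sharp[\lambda(x)\Theta(x)]\,\EE^\sharp\Theta(x)^{-1}\big)^{1/2}
\]
is locally bounded, and $\lambda$ is tight in $\XX$ under $\PP^\sharp$. Under $\PP_n$, the circular means of $\log\lambda$ are tight by Jensen's formula and the intensity bound. The circular means of its negative part are tight by \eqref{lower}. By subharmonicity, $\lambda$ is tight under $\PP_n$ as well.

Pass to a subsequence along which $\alpha_n\to\alpha>0$ and the laws of $\lambda$ under $\PP_n$ and $\PP^\sharp$ converge, with limiting expectations $\EE$ and $\EE'$. By \eqref{lower} and Fatou's lemma,
\begin{equation}\label{almost}
\sup_z\EE\lambda(z)^{-q}\le C .
\end{equation}

Fix $x$. The laws of $\lambda$ under $\Theta(x)\PP^\sharp$ are tight, because $\Theta(x)$ is bounded in $L^2(\PP^\sharp)$. Integrating \eqref{indep} over $\tau\in[0,1]$ shows that their finite-dimensional limits are those of $\EE'$. We can therefore pass to the limit in \eqref{linked} when $\Psi$ is bounded, continuous, compactly supported in $x$ and zero for large $\lambda(x)$. These functions determine measures, so for all measurable $\Psi\ge0$,
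\begin{equation}\label{limitlinked}
\EE\sum_{x\in\omega}\Psi(x,\lambda^x)=\alpha\,\EE'\int\Psi(x,\lambda)\lambda(x)\,\dd v(x).
\end{equation}

\step{Step 6: Recovering the normalization}
We first show that $\sup_y\PP'(\lambda(y)<\delta)\to0$ as $\delta\to0$. By subharmonicity, $\int_{\DD_{1/2}}\lambda\,\dd v\ge c\lambda(0)=c$. Also $\lambda^x(y)\ge|x|^\beta\lambda(y)$. So \eqref{limitlinked} gives
\[
c\alpha\,\PP'(\lambda(y)<\delta)\le\EE\sum_{x\in\omega\cap\DD_{1/2}}1_{\{|x|^\beta\lambda(y)<\delta\}} .
\]
The right side tends to zero uniformly in $y$, by \eqref{almost} and the correlation bounds.

Let $B_k=B(z_k,1/2)$ with $|z_k|\to1$, and put
\[
T_k(\lambda)=\frac1{v(B_k)}\sum_{y\in\omega\cap B_k}\frac1{\lambda_y(y)} .
\]
By \eqref{limitlinked}, the terms with $\lambda^y(y)<\delta$ have total mean at most $\alpha\sup_y\PP'(\lambda(y)<\delta)$. The sum of the others is bounded in $L^2$. Hence $(T_k)$ is uniformly integrable. By the theorems of Dunford--Pettis and Mazur, suitable convex combinations of $(T_l)_{l\ge k}$ converge in $L^1$ and almost surely as $k\to\infty$. Define $T$ on all of $\XX$ as their lower limit. Then
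\[
T(a\lambda)=T(\lambda)/a\quad(a>0),\qquad T(\lambda_x)=T(\lambda)\quad(x\in\omega).
\]

Let $F$ be bounded and continuous. Take $\Psi(y,\lambda)=1_{B_k}(y)F(\lambda)/(v(B_k)\lambda(y))$ in \eqref{limitlinked}. Since $\lambda^y\to\lambda$ as $|y|\to1$, we obtain $\alpha\EE'F=\EE[TF]$. Thus
\begin{equation}\label{final}
\EE\sum_{x\in\omega}\Psi(x,\lambda^x)=\EE\int\Psi(x,\lambda)\,T(\lambda)\lambda(x)\,\dd v(x).
\end{equation}
Taking $\Psi=1_{\{T=0\}}$ shows that $\omega$ is empty on $\{T=0\}$. If $\omega$ is empty, the circular means of $\log\lambda$ tend to $-\infty$, which has probability zero by \eqref{almost}. So $0<T<\infty$ almost surely. Put $\lambda^*=T(\lambda)\lambda$. Since $\lambda^*_x=T(\lambda^x)\lambda^x$, equation \eqref{final} says that $\lambda^*$ is an equilibrium state.

Finally, apply Lemma~\ref{fractions} to $\lambda^*\circ T_z$. By \eqref{almost}, the boundary term is $T^{-q}(1-r^2)^{pL/2}$ times a variable of bounded mean, so it tends to zero in probability as $r\to1$. By \eqref{gnz} and Lemma~\ref{basic},
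\[
\EE\lambda^*(z)^{-q}\le C\int w_z\,\EE(\lambda^*)^{1-q}\,\dd v\le C .
\]
Hence $\lambda^*$ is complete, and it has the same zeros as $\lambda$.

\step{Step 7: Conclusion}
A complete equilibrium state therefore exists, and we have shown that it is unique. Let $\mathcal B^\beta$ be its zero set. By Hurwitz's theorem, every subsequence of the outlier processes has a further subsequence converging to $\mathcal B^\beta$, which proves convergence. Uniqueness also gives invariance under the automorphisms of $\DD$. Then $\EE\log\lambda^*$ is constant, and \eqref{poisson} shows that the intensity is $Lv$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{extremal}]
Take $\varphi(z)=1/z$. The smallest modulus is a continuous function of a nonempty configuration in $\DD$, and $\mathcal B^\beta$ is almost surely nonempty. This gives the convergence. Since the intensity is $Lv$ and $\rho^{(2)}\le C$, we have $\PP(\mathcal B^\beta\cap\DD_r\ne\emptyset)=Lr^2+O(r^4)$.
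\end{proof}

\section{Appendix: Two estimates}

\subsection{Density bounds}

The results of this subsection hold for every $\beta>0$.

\begin{lemma}[A bound independent of the external field]\label{density}
Let $O\subset\CC$ be an open disk and $\omega$ a finite point process. Suppose that, for some finite measure $\EE'$ on configurations and all $\Psi\ge0$,
\[
\EE\sum_{x\in\omega\cap O}\Psi(x,\omega\setminus x)=\int_O\EE'[\Psi(x,\omega)\,\mathsf p(x,\omega)]\,\dd A(x).
\]
Suppose also that $\mathsf p(\cdot,\omega)/\prod_{y\in\omega\cap O}|\cdot-y|^\beta$ is log-subharmonic in $O$, and that the Euclidean intensity $\rho=\EE'\mathsf p$ is bounded. Then $\rho(x)\le C\operatorname{dist}(x,\partial O)^{-2}$.
\end{lemma}

\begin{proof}
Let $D=\sup_x\operatorname{dist}(x,\partial O)^2\rho(x)$. Fix $x$ and put $r=\operatorname{dist}(x,\partial O)/4$. For $|y-x|<r/8$, let $N(y)$ count the points of $\omega$ within $r/4$ of $y$. By Jensen's formula, $\mathsf p(y,\omega)$ is at most $2^{-\beta N(y)}$ times the average of $\mathsf p(\cdot,\omega)$ over $\{r/2<|\cdot-y|<r\}$. Hence
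\[
\EE'[\mathsf p(y,\omega)1_{\{N(y)\ge k\}}]\le2^{-\beta k}D/(4r^2).
\]
At most $k$ points within $r/8$ of $x$ can have fewer than $k$ neighbors within $r/4$. So the integral of $\EE'[\mathsf p(y,\omega)1_{\{N(y)<k\}}]$ over $|y-x|<r/8$ is at most $k$. Since $\rho$ is subharmonic, we obtain $D\le Ck+4\cdot2^{-\beta k}D$. Choose $k$ large.
\end{proof}

For our gases, fixing some of the particles multiplies $\mathsf p$ by a log-subharmonic function. The lemma thus applies to their reduced Palm measures, and it bounds all correlation functions by induction.

\begin{corollary}\label{gasbounds}
Consider the gas on $\DD_r$ with activity $a=(1-|z|^2)^{2-\beta/2}e^h$, where $h$ is harmonic in $\DD_r$ and continuous on $\overline\DD_r$. Put $\lambda=a\prod_{y\in\omega}s(\cdot,y)^\beta$. Then $\rho^{(k)}\le C^k$ at points with $1-|x|\ge2(1-r)$. If $1-|x|\ge10(1-r)$ and $s(x,y)\le1/2$, then
\[
\EE[\lambda(x)\lambda(y)]\le C,\qquad\rho^{(2)}(x,y)\le Cs(x,y)^\beta .
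\]
\end{corollary}

\begin{proof}
The insertion rate with respect to area is $\lambda/(\pi(1-|z|^2)^2)$. It satisfies the hypothesis of Lemma~\ref{density}, because $-\log(1-|z|^2)$ is subharmonic. This gives the first bound. Next, $\rho^{(2)}(x,y)=s(x,y)^\beta\EE[\lambda(x)\lambda(y)]$, and $(1-|y|^2)^{\beta/2-2}\EE[\lambda(x)\lambda(y)]$ is subharmonic in $y$. Apply the maximum principle on $B(x,1/2)$.
\end{proof}

\subsection{Partial fractions}

\begin{lemma}[A lower bound from the zeros]\label{fractions}
Let $0<\beta<4$, $p=\min(1,\beta)$, $q=p/\beta$ and
\[
w(x)=|x|^{-p}(1-|x|^2)^{p(1+L/2)} .
\]
Then $p(1+L/2)>1$, so that $w\in L^1(v)$. Let $1/2\le r<1$ and $\lambda=(1-|z|^2)^{2-\beta/2}|f|^\beta\in\XX$. Assume that the zeros of $f$ in $\DD_r$ are simple, and that $f$ does not vanish at $0$ or on $\partial\DD_r$. Then
\[
\lambda(0)^{-q}\le\int_\TT|f(r\zeta)|^{-p}\,\dd\zeta+C\sum_{x\in\omega\cap\DD_r}w(x)\,\lambda_x(x)^{-q}.
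\]
\end{lemma}

\begin{proof}
The inequality $p(1+L/2)>1$ follows from $1+L/2=\frac12+\frac2\beta$. The function
\[
R(z)=\frac1{f(z)}-\sum_{x\in\omega\cap\DD_r}\frac1{f'(x)(z-x)}
\]
is holomorphic near $\overline\DD_r$. If $p=1$, then $R(0)$ is the mean of $1/f$ over $\partial\DD_r$. If $p<1$, use the subharmonicity of $|R|^p$ and the bound $\int_\TT|r\zeta-x|^{-p}\dd\zeta\le C$. In both cases
\[
|f(0)|^{-p}\le\int_\TT|f(r\zeta)|^{-p}\dd\zeta+C\sum_x|xf'(x)|^{-p}.
\]
To conclude, note that $\lambda_x(x)=(1-|x|^2)^{2+\beta/2}|f'(x)|^\beta$.
\end{proof}

\end{document}
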